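\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{utheorem}{Theorem}
\renewcommand{\theutheorem}{\Alph{utheorem}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{qn}[equation]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\AS}{AS}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lie}[1]{\mathfrak{#1}}
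\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\be}{\mathbf{e}}

\begin{document}
\title{Convexity and saturation for the $K$-types of simple modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 17B10, 22E46; Secondary: 16S32, 52B20}
\keywords{$K$-type, Weyl polyhedron, saturation, asymptotic support,
basic affine space}

\begin{abstract}
The weights of a simple highest weight module over a semisimple Lie
algebra are the points of a coset of the root lattice that lie in a
polyhedron. We prove a form of this statement for every simple module
with a rational action of a connected reductive group $K$, and in
particular for every irreducible admissible representation of a connected
real reductive group. There is an integer $d$, independent of the module,
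such that in each residue class modulo $d$ the highest weights of the
$K$-types are exactly the lattice points of a convex polyhedron. These
polyhedra are defined by a fixed finite set of linear forms, and for a
given module they lie within a uniformly bounded distance of one another.
It follows that the asymptotic $K$-support of an irreducible
representation is convex, even when its associated variety is reducible.

We also show that the multiplicities are log-concave up to a uniform
constant, and we find the directions of the faces away from the walls of
the Weyl chamber. As an application, we give a cancellation-free formula
for the weights of all simple highest weight $\lie{gl}(m|n)$-modules.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let a connected complex reductive group $K$ act on a Lie algebra
$\lie g$, and compatibly on a simple $\lie g$-module $M$. Which
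irreducible $K$-modules occur in $M$? When $K$ is a maximal torus, this
asks for the weights of $M$. When $M$ is a Harish-Chandra module, it asks
for the $K$-types of an irreducible representation of a real reductive
group. Kazhdan--Lusztig theory often computes the multiplicities, but it
does so by alternating sums, from which it is hard to see which
multiplicities are nonzero.

Khare \cite{Kh} settled the question for the weights of simple highest
weight modules: they are the lattice points of a polyhedron, which
generalizes the Weyl polytope. His theorem and its later extensions
concern a maximal torus, and rest on the $\lie{sl}_2$-subalgebras
attached to roots. For nonabelian $K$, the closest general result known
to us is asymptotic. It says that the limit cone of the $K$-types of a
Harish-Chandra module is a finite \emph{union} of convex cones, one for
each component of the associated variety \cite{Ko}.

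We show that convexity is a consequence of simplicity alone. Our main
result, Theorem \ref{TA}, describes the $K$-types of an arbitrary simple
module as the lattice points of polyhedra, one for each residue class
modulo a fixed integer. No highest weight vector, unitarity or finiteness
of multiplicities is assumed. The theorem applies to:
\begin{itemize}
\item the $K$-types of all irreducible admissible representations of
connected real reductive groups;
\item the branching of simple highest weight modules to reductive
subalgebras that act on them locally finitely and semisimply;
\item all simple weight modules over finite-dimensional Lie algebras and
superalgebras, relative to an algebraic torus;
\item all simple equivariant $\cD$-modules on smooth affine varieties.
\end{itemize}

The proof has three steps. Using differential operators on the basic
affine space of $K$, we make the highest weight vectors of $M$ into a
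simple graded module over an almost commutative algebra. Since this
module is generated by each of its homogeneous vectors, any two $K$-types
are opposite corners of a ``box'' of $K$-types. Finally, we show that
every set of lattice points with this property is polyhedral, and is
saturated in residue classes.

\subsection{Organization of the paper}
Section \ref{S2} states the results and relates them to earlier work.
Section \ref{S3} constructs the boxes, and Section \ref{S4} deduces the
main theorem and the multiplicity bound. Section \ref{S5} treats
$K$-types far from the walls of the Weyl chamber. The application to Lie
superalgebras is in Section \ref{S6}.

\section{Main results and literature survey}\label{S2}

\subsection{Notation and preliminaries}

We write $\Z_+$ and $\R_+$ for the nonnegative integers and reals. Let
$K$ be a connected complex reductive group, with Lie algebra $\lie k$ and
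Borel subgroup $TN$. Let $\Lambda$ be the character lattice of the
maximal torus $T$, let $r$ be its rank, and fix a Euclidean norm on
$\Lambda_\R$. For $\mu$ in the set $\Lambda^+$ of dominant weights,
$V_\mu$ is the irreducible $K$-module of highest weight $\mu$. For a
rational $K$-module $M$, put
\[
[M:V_\mu] := \dim \Hom_K(V_\mu,M) \in \Z_+ \cup \{\infty\}, \qquad
\supp M := \{ \mu \in \Lambda^+ : [M:V_\mu] \neq 0 \},
\]
and let $\cP(M) := \conv (\supp M) \subset \Lambda_\R$.

A \emph{polyhedron} is an intersection of finitely many closed
half-spaces. We order $\R^s$ coordinatewise. An \emph{order ideal} is a
subset $\Delta \subset \Z_+^s$ that contains every $\bk \in \Z_+^s$ lying
below an element of $\Delta$. A list $\Gamma = (\gamma_1,\dots,\gamma_s)$
in $\Lambda$ is also viewed as the linear map $\by \mapsto \sum_i y_i
\gamma_i$, and $\|\Gamma\| := \sum_i |\gamma_i|$.

\begin{defn}
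An \emph{almost commutative $K$-algebra} is an associative unital
$\C$-superalgebra $\cU$ with a rational action of $K$ by automorphisms,
and with a $K$-stable exhaustive filtration $\cU_{\leq 0} \subset
\cU_{\leq 1} \subset \cdots$ such that $\gr \cU$ is supercommutative and
finitely generated. A \emph{$(\cU,K)$-module} is a $\cU$-module with a
rational $K$-action such that $g(um) = (gu)(gm)$. It is \emph{simple} if
it is nonzero and has no $K$-stable submodules other than $0$ and itself.
All structures respect parity. For an ordinary algebra, everything is
even.
\end{defn}

The main example is the enveloping algebra of a finite-dimensional Lie
algebra or superalgebra $\lie g$ on which $K$ acts. Another is the ring
of differential operators on a smooth affine $K$-variety. If $(\lie g,K)$
is a Harish-Chandra pair, then a simple $(\lie g,K)$-module is a simple
$(U(\lie g),K)$-module. A simple weight module over a semisimple Lie
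algebra becomes one, for the adjoint torus, once its weights are
translated into the root lattice.

\subsection{Motivation 1: weights of simple highest weight modules}

The following theorem answered a question of Bump.

\begin{theorem}[Khare \cite{Kh}]\label{Tkhare}
Let $L(\lambda)$ be a simple highest weight module over a complex
semisimple Lie algebra with root lattice $Q$. Then $\conv \wt L(\lambda)$
is a polyhedron, and
$\wt L(\lambda) = (\lambda + Q) \cap \conv \wt L(\lambda)$.
\end{theorem}

Dhillon and Khare \cite{DK1,DK2} extended the formula for the weights,
and the description of the faces, to Kac--Moody algebras. Khare and Teja
\cite{KT} then found the weights of all highest weight modules. Supports
of simple weight modules were studied through parabolic induction by
Fernando \cite{Fe} and by Dimitrov, Mathieu and Penkov \cite{DMP}. Musson
and Van den Bergh \cite{MV} obtained polyhedral supports for simple
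weight modules over torus invariants of Weyl algebras.

\begin{qn}\label{Q1}
What remains of Theorem \ref{Tkhare} for an arbitrary simple module and
an arbitrary connected reductive group?
\end{qn}

Two examples limit what one can expect.

\begin{example}\label{Ex}\hfill
\begin{enumerate}
\item Simplicity is needed \cite[\S 5]{Kh}. Take the Verma module of
highest weight $0$ over $\lie{sl}_2 \oplus \lie{sl}_2$, with generator
$v$, and divide by the submodule generated by $f_1f_2v$. The weights of
the quotient lie on two rays, while their convex hull is a quadrant.

\item One polyhedron and one lattice do not suffice. In an irreducible
spherical principal series of $SL_3(\R)$, the $SO(3)$-type of spin $j$
has multiplicity $\frac14(2j+1+3(-1)^j)$. So the support is
$\{0,2,3,4,\dots\}$. Its even part and its odd part, however, are each
saturated in their residue class.
\end{enumerate}
\end{example}

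\subsection{Motivation 2: moment cones of irreducible representations}

If $Z$ is an irreducible affine $K$-variety, then $\supp \C[Z]$ is a
finitely generated monoid, because a product of nonzero highest weight
vectors is nonzero. Hence the \emph{moment cone} $\R_+ \supp \C[Z]$ is
convex and polyhedral. This is the algebraic form, due to Mumford and
Brion \cite{Br}, of Kirwan's convexity theorem \cite{Kir}.

A module has no product. Its substitute for the moment cone is the
\emph{asymptotic support} of Kashiwara and Vergne \cite{KV}:
\[
\AS(M) := \big\{ \lim_{j} \epsilon_j \mu_j \ : \ \mu_j \in \supp M,\
\epsilon_j > 0,\ \epsilon_j \to 0 \big\}.
\]
This cone governs the admissibility of restrictions to compact subgroups,
and is known to have the following form.

\begin{theorem}[{Kobayashi \cite[Proposition 2.6]{Ko}}]\label{Tkob}
Let $M$ be a Harish-Chandra module of finite length for a connected
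linear real reductive group. Then $\AS(M)$ is the union of the moment
cones of the irreducible components of the associated variety of $M$.
\end{theorem}

Irreducible representations often have reducible associated varieties.
The following question therefore cannot be answered by commutative
convexity theorems alone.

\begin{qn}\label{Q2}
Is $\AS(M)$ convex when $M$ is simple?
\end{qn}

\subsection{Main results: 1. Convexity and saturation}

Our main theorem answers Question \ref{Q1}.

\begin{utheorem}\label{TA}
Let $\cU$ be an almost commutative $K$-algebra. There exist an integer
$d \geq 1$, a finite set $\mathscr L \subset \Hom(\Lambda,\Z)$ and a
constant $C$, depending only on $(\cU,K)$, with the following properties.
Let $M$ be any simple $(\cU,K)$-module, let $S = \supp M$, and let $c \in
\Lambda/d\Lambda$ be a residue class that meets $S$. Then:
\begin{enumerate}
\item $S \cap c = c \cap \conv(S \cap c)$.
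\item Each of $\cP(M)$ and $\conv(S \cap c)$ is a polyhedron of the form
$\{ x : \ell(x) \leq b_\ell \text{ for all } \ell \in \mathscr L \}$,
with $b_\ell \in \Z \cup \{\infty\}$.
\item Every point of $\cP(M)$ is within distance $C$ of $S \cap c$.
\end{enumerate}
\end{utheorem}

Thus a bounded number of integers determines the $K$-types of any simple
module. That the closure of $\cP(M)$ is a polyhedron is a standard
consequence of finite generation. The content of the theorem is that the
$K$-types fill this polyhedron, and that $d$, $\mathscr L$ and $C$ do not
depend on $M$. In particular, Question \ref{Q2} has a positive answer.

\begin{cor}\label{Cas}
In the setting of Theorem \ref{TA}, $\AS(M)$ is the recession cone of
$\cP(M)$. It is therefore a convex polyhedral cone. Moreover,
\[
\supp M + d\,(\AS(M) \cap \Lambda) \subset \supp M.
\]
For an irreducible admissible representation of a connected linear real
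reductive group, the union of the moment cones of the components of the
associated variety is convex.
\end{cor}

The displayed inclusion should be compared with Vogan's pencils of
$K$-types \cite{Vo}. These have step one, but run only in the direction
of a highest weight of $\lie g/\lie k$. Corollary \ref{Cas} gives pencils
of step $d$ in every asymptotic direction.

\subsection{Main results: 2. Multiplicities and faces}

Theorem \ref{TA} is derived from the first part of the next result.

\begin{utheorem}\label{TB}
Let $\cU$ and $d$ be as in Theorem \ref{TA}. There exist a finite list
$\Gamma = (\gamma_1,\dots,\gamma_s)$ in $\Lambda$ and a constant $C'$,
depending only on $(\cU,K)$, such that every simple $(\cU,K)$-module $M$
has the following properties.
\begin{enumerate}
\item For each $\mu \in \supp M$ there is an order ideal $\Delta_\mu
\subset \Z_+^s$ such that
\[
[M:V_\nu] = \# \{ \bn \in \Delta_\mu : \mu + \Gamma \bn = \nu \}
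\qquad \text{for all } \nu \in \Lambda,
\]
where the left side is read as $0$ if $\nu$ is not dominant.
\item If $\mu,\nu \in \supp M$ are congruent modulo $d\Lambda$, then
$\kappa := (\mu+\nu)/2$ lies in $\supp M$, and
\[
\max\big( [M:V_\mu],\, [M:V_\nu] \big) \leq C'\, [M:V_\kappa].
\]
\end{enumerate}
\end{utheorem}

Part (2) implies midpoint log-concavity up to a constant factor, on each
residue class. It is a coarse analogue, valid for all simple modules, of
Okounkov's asymptotic log-concavity theorem for irreducible varieties
\cite{Ok}. We do not prove a sharp inequality.

The list $\Gamma$ comes from the generators of a ring of invariants, so
it and the constants above are not explicit in general. Away from the
walls of the Weyl chamber, $\Gamma$ can be replaced by the weights of
$\lie g/\lie k$. Call $x \in \Lambda_\R$ \emph{$R$-regular} if $\langle
x,\alpha^\vee \rangle \geq R$ for all positive roots $\alpha$ of $K$.
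Call a list in $\Lambda$ \emph{totally unimodular} if, in some basis of
$\Lambda$, all minors of its matrix lie in $\{0,\pm1\}$.

\begin{utheorem}\label{TC}
Let $(\lie g,K)$ be a Harish-Chandra pair, with $\lie g$ a
finite-dimensional Lie algebra. There is a constant $R$ such that every
simple $(\lie g,K)$-module $M$ has the following properties.
\begin{enumerate}
\item If $\mu \in \supp M$ is $R$-regular, then the tangent cone
$\R_+(\cP(M)-\mu)$ is generated by the weights $\beta$ of $\lie g/\lie k$
such that $\mu+\beta \in \supp M$. Every face of $\cP(M)$ containing an
$R$-regular point is parallel to a subspace spanned by weights of $\lie
g/\lie k$.
\item If the weights of $\lie g/\lie k$ are totally unimodular, then
every $R$-regular point of $\cP(M) \cap \Lambda$ lies in $\supp M$.
\end{enumerate}
\end{utheorem}

Part (2) applies to all irreducible admissible representations of
$U(p,q)$ and of $GL_n(\C)$. In both cases the nonzero weights of $\lie
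g/\lie k$ are differences of coordinate vectors, and the incidence matrix
of a directed graph is totally unimodular.

\subsection{Other connections}

The passage from $K$ to $T$ by way of the basic affine space $K/N$ is the
usual device in the commutative theory \cite{Br}. The algebra $\cA$ of
Section \ref{S3} is a relative of Mickelsson's step algebra \cite{Mi},
which also acts on the highest weight vectors of a module. Kitagawa
\cite{Kit} has used $\cD$-modules on the basic affine space to study
large $\lie g$-modules. Our two substantial inputs are theorems of
Ginzburg and Riche \cite{GR} and of Levasseur and Stafford \cite{LS},
recalled in Theorem \ref{TGR}. Lemma \ref{Lstd} is Macaulay's standard
monomial argument. The box property of Section \ref{S4} is close in
spirit to the exchange axiom for M-convex sets \cite{Mu}.

\subsection{An application of the main results}

For the Lie superalgebras of type $A$ and $Q$, the method gives Theorem
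\ref{Tkhare} exactly, with no residue classes.

\begin{utheorem}\label{TD}
Let $\lie g$ be $\lie{gl}(m|n)$ or $\lie q(n)$, let $\lie h$ be the space
of even diagonal matrices, and let $Q$ be the root lattice.
\begin{enumerate}
\item Let $M$ be a simple $\lie g$-module on which $\lie h$ acts
diagonalizably, with weight spaces of any dimension, and let $\lambda \in
\wt M$. Then $\conv \wt M$ is a polyhedron, and
\[
\wt M = (\lambda+Q) \cap \conv \wt M.
\]

\item Let $\lie g = \lie{gl}(m|n)$, and let $L(\lambda)$ be the simple
module of highest weight $\lambda \in \lie h^*$ for a Borel subalgebra
$\lie b_0 \supset \lie h$. Let $\mathscr B$ be the set of pairs obtained
from $(\lie b_0,\lambda)$ by repeating the moves
\[
(\lie b,\mu) \longmapsto
\begin{cases}
(\lie b',\mu) & \text{if $\alpha$ is odd and } (\mu,\alpha) = 0,\\
(\lie b',\mu-\alpha) & \text{if $\alpha$ is odd and } (\mu,\alpha) \neq 0,\\
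(\lie b',s_\alpha\mu) & \text{if $\alpha$ is even and }
\langle \mu,\alpha^\vee \rangle \in \Z_+.
\end{cases}
\]
Here $\alpha$ is a simple root of $\lie b$, and $\lie b'$ is obtained
from $\lie b$ by replacing $\alpha$ with $-\alpha$. Then $\mathscr B$ is
finite, and with $\Phi^+_{\lie b}$ the set of roots of $\lie b$,
\[
\wt L(\lambda) = \bigcap_{(\lie b,\mu) \in \mathscr B}
\big( \mu - \Z_+ \Phi^+_{\lie b} \big).
\]
\end{enumerate}
\end{utheorem}

The formula in (2) has no cancellations, and needs no assumption of
typicality or integrality.

\section{Standard monomials and the basic affine space}\label{S3}

In this section we prove Theorem \ref{TB}(1). We first treat graded
modules, and then reduce to them.

\subsection{Standard monomials}

\begin{lemma}\label{Lstd}
Let $\cA = \bigoplus_{\gamma \in \Lambda} \cA_\gamma$ be a graded
superalgebra, with an exhaustive filtration $\cA_{\leq 0} \subset
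\cA_{\leq 1} \subset \cdots$ by graded subspaces. Suppose $\gr \cA$ is
supercommutative, and is generated by the symbols of homogeneous elements
$a_i \in \cA_{\gamma_i}$ $(1 \leq i \leq s)$. Write $a^{\bn} := a_1^{n_1}
\cdots a_s^{n_s}$. If $E$ is a graded $\cA$-module generated by a
homogeneous vector $v$, then there is an order ideal $\Delta \subset
\Z_+^s$ such that $\{ a^{\bn} v : \bn \in \Delta \}$ is a basis of $E$.
\end{lemma}

\begin{proof}
Let $p_i$ be the filtration degree of $a_i$, and put $p(\bn) := \sum_i
p_in_i$. Then $\cA_{\leq p}$ is spanned by the $a^{\bn}$ with $p(\bn)
\leq p$. Writing $\be_i$ for the $i$th unit vector, we also have
\begin{equation}\label{Ecomm}
a_i a^{\bn} \in \pm a^{\bn+\be_i} + \cA_{\leq p(\bn+\be_i)-1},
\end{equation}
where $\cA_{\leq -1} = 0$. Order $\Z_+^s$ first by $p(\bn)$ and then
lexicographically. This is a well-ordering $\prec$ that is compatible
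with addition. Let $\Delta$ be the set of $\bn$ such that $a^{\bn}v$ is
not in the span of the $a^{\bk}v$ with $\bk \prec \bn$. The vectors
$a^{\bn}v$ with $\bn \in \Delta$ are independent by construction, and
they span $E$ by induction along $\prec$.

Suppose $\bn \notin \Delta$, and write $a^{\bn}v = \sum_{\bk \prec \bn}
c_{\bk} a^{\bk}v$. Apply $a_i$ and use \eqref{Ecomm} on both sides. This
expresses $a^{\bn+\be_i}v$ through vectors $a^{\bk}v$ with $\bk \prec
\bn+\be_i$. So $\bn+\be_i \notin \Delta$, and $\Delta$ is an order ideal.
\end{proof}

\subsection{Differential operators on $K/N$}

Let $X = K/N$. The right action of $T$ grades the ring of regular
functions on $X$:
\[
F := \C[X] = \bigoplus_{\mu \in \Lambda^+} F_\mu, \qquad
F_\mu \cong V_\mu^*.
\]
Put $F_\mu = 0$ for nondominant $\mu$. Let $\cD$ be the ring of global
differential operators on $X$, filtered by order. It is a rational $K
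\times T$-module, so $\cD = \bigoplus_{\gamma \in \Lambda} \cD_\gamma$
with $\cD_\gamma F_\mu \subset F_{\mu+\gamma}$.

\begin{theorem}\label{TGR}
Suppose $K$ is semisimple and simply connected.
\begin{enumerate}
\item {\rm (Ginzburg--Riche \cite[\S 3.6]{GR})} The symbol map $\gr \cD
\to \C[T^*X]$ is an isomorphism, and the algebra $\C[T^*X]$ is finitely
generated.
\item {\rm (Levasseur--Stafford \cite{LS})} $F$ is a simple
$\cD$-module.
\end{enumerate}
\end{theorem}

\begin{cor}\label{CD}
For every connected reductive $K$, the commutative algebra $\gr \cD$ is
finitely generated, and the map $\cD_{\nu-\mu} \to \Hom_\C(F_\mu,F_\nu)$
is surjective for all $\mu,\nu \in \Lambda^+$.
\end{cor}

\begin{proof}
First let $K$ be semisimple and simply connected. A $\cD$-endomorphism of
$F$ is multiplication by a function that all vector fields annihilate, so
it is a scalar. By the Jacobson density theorem, every linear map $F_\mu
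\to F_\nu$ is the restriction of an element of $\cD$. We may replace this
element by its component of degree $\nu-\mu$.

Both assertions are clear for a torus, and both pass to products. In
general $K = \widetilde K/Z$, where $\widetilde K$ is the product of a
torus and a simply connected group, and $Z$ is finite and central. The
group $Z$ acts freely on $\widetilde K/N$, through the right action of
the maximal torus. So $F$ and $\cD$ are the $Z$-invariants in the
corresponding rings for $\widetilde K$. Equivalently, they are the sums
of the graded pieces whose degrees lie in $\Lambda$. Both assertions
follow.
\end{proof}

\subsection{From $K$-types to weights}

Let $\cU$ be an almost commutative $K$-algebra, and define
\[
\cA := (\cU \otimes \cD)^K, \qquad
\cA_\gamma := (\cU \otimes \cD_\gamma)^K,
\]
with the filtration induced by the tensor product filtration. Since $K$
is reductive,
\[
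\gr \cA = (\gr \cU \otimes \gr \cD)^K.
\]
By Corollary \ref{CD}, the even part of $\gr \cU \otimes \gr \cD$ is a
finitely generated commutative algebra, and the odd part is a finite
module over it. Hilbert's finiteness theorem for invariants and
covariants now shows that $\gr \cA$ is finitely generated. We fix, once
and for all, homogeneous elements
\begin{equation}\label{Egens}
a_i \in \cA_{\gamma_i} \quad (1 \leq i \leq s)
\end{equation}
whose symbols generate $\gr \cA$, and we put $\Gamma :=
(\gamma_1,\dots,\gamma_s)$.

If $M$ is a $(\cU,K)$-module, then $\cA$ acts on
\[
E := (M \otimes F)^K = \bigoplus_{\mu \in \Lambda} E_\mu, \qquad
E_\mu := (M \otimes F_\mu)^K,
\]
and $\cA_\gamma E_\mu \subset E_{\mu+\gamma}$. For dominant $\mu$ we have
$E_\mu = \Hom_K(V_\mu,M)$.

\begin{prop}\label{Pgen}
If $\phi \in E_\mu$ is even or odd, and $\phi(V_\mu)$ generates the
$\cU$-module $M$, then $E = \cA \phi$.
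\end{prop}

\begin{proof}
Write $\phi = \sum_j m_j \otimes f_j$, where the $f_j$ form a basis of
$F_\mu$. The $m_j$ then span $\phi(V_\mu)$. Fix $\nu \in \Lambda^+$, and
consider the map
\[
\cU \otimes \cD_{\nu-\mu} \longrightarrow M \otimes F_\nu, \qquad
a \longmapsto a\phi.
\]
It is $K$-equivariant, because $\phi$ is invariant. Given $j$ and $f \in
F_\nu$, Corollary \ref{CD} provides $\partial \in \cD_{\nu-\mu}$ that
sends $f_j$ to $f$ and kills the other basis vectors. Then $(u \otimes
\partial)\phi = um_j \otimes f$ for all $u \in \cU$. Hence the map is
surjective. Taking $K$-invariants is exact, so $\cA_{\nu-\mu}\phi =
E_\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}(1)]
Let $M$ be simple and $\mu \in \supp M$. Choose a nonzero even or odd
element $\phi \in E_\mu$. The submodule $\cU\phi(V_\mu)$ is $K$-stable
and nonzero, so it equals $M$. By Proposition \ref{Pgen} and Lemma
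\ref{Lstd}, $E$ has a basis $\{ a^{\bn}\phi : \bn \in \Delta_\mu \}$ for
some order ideal $\Delta_\mu$. Since $a^{\bn}\phi \in E_{\mu+\Gamma\bn}$,
the formula follows.
\end{proof}

\begin{remark}
For a module generated by one $K$-type, this argument works at that one
base point. Example \ref{Ex}(1) is of this kind. Simplicity allows every
point of the support to serve as the base point, and this is what
produces convexity.
\end{remark}

\section{Lattice sets joined by boxes}\label{S4}

Until the last subsection, $\Lambda$ is any lattice of rank $r$, and
$\Gamma = (\gamma_1,\dots,\gamma_s)$ is any list in it.

\begin{defn}
For $\mu \in \Lambda$ and $\bn \in \Z_+^s$, the set
\[
\Box(\mu,\bn) := \{ \mu + \Gamma\bk : \bk \in \Z^s,\ 0 \leq \bk \leq \bn \}
\]
is called a \emph{$\Gamma$-box from $\mu$ to $\mu+\Gamma\bn$}. A nonempty
set $S \subset \Lambda$ is \emph{$\Gamma$-convex} if, for all $\mu,\nu
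\in S$, it contains a $\Gamma$-box from $\mu$ to $\nu$.
\end{defn}

By Theorem \ref{TB}(1), the support of a simple module is $\Gamma$-convex
for the list \eqref{Egens}.

\subsection{The convex hull}

Choose a finite set $\mathscr L_\Gamma \subset \Hom(\Lambda,\Z)$ such
that every cone generated by a sublist of $\Gamma$ is defined by
inequalities $\ell \leq 0$ with $\ell \in \mathscr L_\Gamma$.

\begin{prop}\label{Ppoly}
Let $S$ be $\Gamma$-convex, and let $P = \conv S$.
\begin{enumerate}
\item For $\mu \in S$, the cone $\R_+(P-\mu)$ is generated by those
$\gamma_i$ for which $\mu+\gamma_i \in S$.
\item $P = \{ x : \ell(x) \leq \sup_S \ell \text{ for all } \ell \in
\mathscr L_\Gamma \}$. In particular, $P$ is a polyhedron.
\item Every $x \in P$ is a convex combination of points of $S$ that are
within distance $r\|\Gamma\|$ of $x$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $\Box(\mu,\bn) \subset S$, then $\mu+\gamma_i \in S$ whenever $n_i
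> 0$. So $S-\mu$ lies in the stated cone. The other inclusion is clear.

(2) We first show that $P$ is a polyhedron. Fix $\mu \in S$. The set of
$\bn$ with $\Box(\mu,\bn) \subset S$ is an order ideal, and $\bn \mapsto
\mu+\Gamma\bn$ maps it onto $S$. By Dickson's lemma, an order ideal is a
finite union of sets $\bn_t + \sum_{i \in J_t} \Z_+\be_i$. Hence
\[
S = \bigcup_t \Big( \nu_t + \sum_{i \in J_t} \Z_+\gamma_i \Big),
\qquad \nu_t := \mu + \Gamma\bn_t,
\]
and $\mu + \Z_+\gamma_i \subset S$ for every $i$ in $J := \bigcup_t J_t$.
It follows that the closure of $P$ is $\conv\{\nu_t\} + \mathcal R$,
where $\mathcal R := \sum_{i \in J} \R_+\gamma_i$, and that $\mu +
\mathcal R \subset P$. Now $\mathcal R$ is the recession cone of the
closure of $P$, so it does not depend on $\mu$. Therefore $S + \mathcal R
\subset P$, and $P = \conv\{\nu_t\} + \mathcal R$.

Let $x \notin P$. Some linear form is larger at $x$ than its maximum on
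$P$, and this maximum is attained at a point $\mu \in S$. So $x - \mu
\notin \R_+(P-\mu)$. By (1), there is $\ell \in \mathscr L_\Gamma$ that
is nonpositive on this cone and positive on $x-\mu$. Then $\ell(x) >
\ell(\mu) = \sup_S \ell$, which proves (2).

(3) By Carath\'eodory's theorem, it suffices to prove the following by
induction on $t$: a convex combination $x$ of $t+1$ points of $S$ is also
a convex combination of points of $S$ within distance $t\|\Gamma\|$ of
$x$. The case $t=0$ is trivial.

Write $x = \mu + \theta(y-\mu)$, where $\mu \in S$, $0 \leq \theta \leq
1$, and $y$ is a convex combination of $t$ points of $S$. By induction,
$y$ is a convex combination of points $\nu \in S$ within distance
$(t-1)\|\Gamma\|$ of $y$. So $x$ is a convex combination of the points
$x_\nu := \mu + \theta(\nu-\mu)$, and these are within the same distance
of $x$. Choose a box $\Box(\mu,\bn) \subset S$ from $\mu$ to $\nu$. The
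vector $\theta\bn$ is a convex combination of the integer vectors $\bk$
obtained by rounding each of its coordinates up or down. These satisfy $0
\leq \bk \leq \bn$. Hence $x_\nu$ is a convex combination of the points
$\mu+\Gamma\bk \in S$, which are within distance $\|\Gamma\|$ of $x_\nu$.
\end{proof}

\subsection{Saturation}

Fix a basis of $\Lambda$, with coordinates $x_1,\dots,x_r$. Let $D \geq
1$ be the least common multiple of the nonzero minors of the matrix
$\Gamma$, and put
\[
H_j := \{ x \in \Lambda_\R : x_1 = \dots = x_j = 0 \}
\qquad (0 \leq j \leq r).
\]
The next two lemmas halve a box and slice a box. Each loses only a
bounded factor of divisibility.

\begin{lemma}\label{Lhalf}
Let $e \geq 1$ be an integer, and let $\bn \in \Z_+^s$ satisfy $\Gamma\bn
\in 2(s+1)De\Lambda$. Then there is $\bn' \in e\Z_+^s$ with $\bn' \leq
\bn$ and $\Gamma\bn' = \frac12 \Gamma\bn$.
\end{lemma}

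\begin{proof}
Put $q = 2(s+1)$. The polyhedron $\{ \by \in \R_+^s : \Gamma\by =
\Gamma\bn \}$ is the sum of the convex hull of its vertices and a cone
contained in $\R_+^s$. By Carath\'eodory's theorem, it has vertices
$\by_0,\dots,\by_s$ such that
\[
\bn \geq \sum_{t=0}^s \theta_t \by_t, \qquad \theta_t \geq 0, \quad
\sum_t \theta_t = 1.
\]
The columns of $\Gamma$ indexed by the nonzero coordinates of a vertex
are linearly independent. So Cramer's rule gives $\by_t \in qe\Z_+^s$.
Since $\sum_t \lfloor q\theta_t \rfloor \geq q-(s+1) = q/2$, we can
choose integers $0 \leq q_t \leq q\theta_t$ with sum $q/2$. Then $\bn' :=
\sum_t (q_t/q)\by_t$ has the required properties.
\end{proof}

\begin{lemma}\label{Lslice}
Let $e \geq 1$ be an integer, $\mu \in De\Lambda$ and $\bn \in De\Z_+^s$.
Every point of $H_j$ on the segment $[\mu,\mu+\Gamma\bn]$ is a convex
combination of points of $\Box(\mu,\bn) \cap H_j \cap e\Lambda$.
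\end{lemma}

\begin{proof}
Such a point is the image, under $\by \mapsto \mu+\Gamma\by$, of a point
of the polytope
\[
\{ \by \in \R^s : 0 \leq \by \leq \bn,\ \mu+\Gamma\by \in H_j \}.
\]
So it suffices to show that every vertex $\by$ of this polytope lies in
$e\Z^s$. The coordinates $y_i$ that equal $0$ or $n_i$ lie in $De\Z$. The
remaining coordinates are the unique solution of a linear system whose
matrix is a submatrix of $\Gamma$, and whose right side has entries in
$De\Z$. By Cramer's rule, they lie in $e\Z$.
\end{proof}

We also use an elementary fact. A hyperplane section of a polytope is the
convex hull of the points of the hyperplane that lie on segments between
vertices. Consequently, for $1 \leq j \leq r$:
\begin{equation}\label{Esection}
\begin{minipage}{0.84\textwidth}
if $Z \subset H_{j-1}$ and $0 \in \conv Z$, then $0$ is a convex
combination of points of $H_j$, each of which lies on a segment
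$[\mu,\nu]$ with $\mu,\nu \in Z$.
\end{minipage}
\end{equation}

\begin{prop}\label{Psat}
Let $S$ be $\Gamma$-convex, and let $d = (2(s+1)D^2)^r$. Then $S \cap c =
c \cap \conv(S \cap c)$ for every $c \in \Lambda/d\Lambda$. If $D=1$,
then moreover $S = \Lambda \cap \conv S$.
\end{prop}

\begin{proof}
Translates of $S$ are $\Gamma$-convex. So it suffices to show that $0 \in
\conv(S \cap d\Lambda)$ implies $0 \in S$. Put $b = 2(s+1)D^2$, and
\[
S_j := S \cap H_j \cap b^{r-j}\Lambda \qquad (0 \leq j \leq r).
\]
We prove by induction that $0 \in \conv S_j$. For $j=0$ this is the
hypothesis. For $j=r$ it says that $0 \in S$, since $H_r = \{0\}$.

By \eqref{Esection}, the inductive step reduces to the following claim:
if $\mu,\nu \in S_{j-1}$ and $z \in [\mu,\nu] \cap H_j$, then $z \in
\conv S_j$. Exchanging $\mu$ and $\nu$ if necessary, we may assume that
$z$ lies between $\mu$ and the midpoint of the segment. Choose a box
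$\Box(\mu,\bn) \subset S$ from $\mu$ to $\nu$, and put $e = b^{r-j}$.
Then
\[
\Gamma\bn = \nu-\mu \in be\Lambda = 2(s+1)D \cdot De\,\Lambda.
\]
Lemma \ref{Lhalf}, with $De$ in place of $e$, gives $\bn' \in De\Z_+^s$
such that $\bn' \leq \bn$ and $\mu+\Gamma\bn'$ is the midpoint. Now
$\Box(\mu,\bn') \subset S$ and $\mu \in De\Lambda$. So Lemma \ref{Lslice}
shows that $z \in \conv S_j$.

If $D=1$, use the sets $S_j := S \cap H_j$ instead. Lemma \ref{Lslice}
with $e=1$ then applies directly to $\Box(\mu,\bn)$, and no halving is
needed.
\end{proof}

\subsection{Proof of the results}

We now take $\Gamma$ to be the list \eqref{Egens}, and $d$ to be as in
Proposition \ref{Psat}.

\begin{proof}[Proof of Theorem \ref{TA}]
The set $S$ is $\Gamma$-convex, so (1) is Proposition \ref{Psat}.

Let $\mu \in S \cap c$ and $\nu \in S$, and choose a box $\Box(\mu,\bn)
\subset S$ from $\mu$ to $\nu$. Write $\bn = d\bk + \bn_0$, where $\bk
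\in \Z_+^s$ and $\bn_0 \in \{0,\dots,d-1\}^s$. The point $\mu +
d\,\Gamma\bk$ lies in $S \cap c$, and is within distance $d\|\Gamma\|$ of
$\nu$. Together with Proposition \ref{Ppoly}(3), this proves (3) with $C
= (r+d)\|\Gamma\|$.

Let $\Gamma'$ be the list of all $\Gamma\bn'$ with $\bn' \in
\{0,\dots,d\}^s$. If $\nu$ also lies in $c$, then $\Gamma\bn_0 \in
d\Lambda$. The $\Gamma'$-box from $\mu$ with $k_i$ steps $d\gamma_i$ for
each $i$, and one step $\Gamma\bn_0$, then ends at $\nu$ and lies in $S
\cap c$. So $S \cap c$ is $\Gamma'$-convex. Proposition \ref{Ppoly}(2)
now gives (2), with $\mathscr L = \mathscr L_\Gamma \cup \mathscr
L_{\Gamma'}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cas}]
By Theorem \ref{TA}(3), the sets $S$, $\cP(M)$ and $\conv(S \cap c)$ are
at finite Hausdorff distance from one another, for every class $c$ that
meets $S$. So they have the same limit cone. For a polyhedron, the limit
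cone is the recession cone. If $\mu \in S \cap c$ and $\xi \in \AS(M)
\cap \Lambda$, it follows that $\mu + d\xi \in c \cap \conv(S \cap c) = S
\cap c$. The last assertion follows from Theorem \ref{Tkob}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}(2)]
We use the proximity theorem of Cook, Gerards, Schrijver and Tardos
\cite[Theorem 17.2]{Sch}, with zero objective function. It says the
following. Suppose a polyhedron in $\R^s$ is defined by an integer matrix
whose minors are at most $D$ in absolute value, and that it contains an
integer point. Then each of its points is within $\ell^\infty$-distance
$sD$ of one of its integer points.

We may assume $r \geq 1$, so that $2(s+1)D$ divides $d$. Let $\bn \in
\Delta_\mu$ satisfy $\Gamma\bn = \nu-\mu$. The polytope
\[
\{ \by \in \R^s : 0 \leq \by \leq \bn,\ \Gamma\by = \kappa-\mu \}
\]
contains $\bn/2$. By Lemma \ref{Lhalf}, it contains an integer point. So
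it contains an integer point $\bn'$ with $\|\bn'-\bn/2\|_\infty \leq sD$.
As $\Delta_\mu$ is an order ideal, $\bn' \in \Delta_\mu$. Each $\bn'$
arises from at most $C' := (4sD+1)^s$ vectors $\bn$. By Theorem
\ref{TB}(1), $[M:V_\nu] \leq C'[M:V_\kappa]$. Exchanging $\mu$ and $\nu$
completes the proof.
\end{proof}

\section{$K$-types far from the walls}\label{S5}

In this section $(\lie g,K)$ is as in Theorem \ref{TC}, $\cU = U(\lie
g)$, and $\lie p := \lie g/\lie k$. Let $\mathrm B$ be the list of
weights of $\lie p$, with multiplicities. We show that nearby regular
$K$-types are joined by $\mathrm B$-boxes. The reason is that tensoring
with $V_\mu$ looks more and more like a shift of weights as $\mu$ moves
away from the walls.

Fix a maximal compact subgroup of $K$ that meets $T$ in a maximal torus.
All inner products below are invariant under it. Let $v_\mu \in V_\mu$ be
a highest weight vector of norm one. For a finite-dimensional $K$-module
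$Y$, define $\pi : Y \otimes V_\mu \to Y$ by requiring $\pi(w) \otimes
v_\mu$ to be the orthogonal projection of $w$ onto $Y \otimes v_\mu$.

\begin{lemma}\label{Lasym}
Given $Y$ and $0 < \epsilon < 1$, there is $R$ such that for all
$R$-regular $\mu \in \Lambda^+$, the map $\pi : (Y \otimes V_\mu)^N \to
Y$ is bijective, and
\[
\| w - \pi(w) \otimes v_\mu \| \leq \epsilon \|w\|
\qquad \text{for all } w \in (Y \otimes V_\mu)^N.
\]
\end{lemma}

\begin{proof}
For large $R$, Weyl's character formula gives $Y \otimes V_\mu \cong
\bigoplus_\beta V_{\mu+\beta}^{\oplus \dim Y_\beta}$. So bijectivity
follows from the estimate. To prove the estimate, we may assume that $w$
has weight $\mu+\beta$, where $\beta$ is a weight of $Y$. Write $w =
\sum_\eta w_\eta$ with $w_\eta \in Y_{\beta+\eta} \otimes
(V_\mu)_{\mu-\eta}$. Here $\eta$ runs over a finite set of sums of
positive roots, which does not depend on $\mu$, and $w_0 = \pi(w) \otimes
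v_\mu$.

Fix an invariant form on $\lie k$ that is positive definite on
$\Lambda_\R$. Normalize root vectors so that $e_{-\alpha}$ is adjoint to
$e_\alpha$ and $(e_\alpha,e_{-\alpha}) = 1$. Let $\rho$ be half the sum
of the positive roots. Evaluating the Casimir operator of $V_\mu$ gives
\[
\sum_{\alpha>0} \| (1 \otimes e_\alpha) w \|^2 =
\sum_\eta \Big( (\mu+\rho,\eta) - \tfrac12 (\eta,\eta) \Big)
\| w_\eta \|^2.
\]
Since $w$ is $N$-invariant, $(1 \otimes e_\alpha)w = -(e_\alpha \otimes
1)w$. So the left side is at most $\|w\|^2$ times a constant that depends
only on $Y$. For $\eta \neq 0$, the coefficient of $\|w_\eta\|^2$ tends
to infinity with $R$. The estimate follows.
\end{proof}

\begin{prop}\label{Plocal}
For each $k$ there is $R$ with the following property. Let $\mu \in
\Lambda^+$ be $R$-regular, and let $\overline M$ be the quotient of
$S(\lie p) \otimes V_\mu$ by a graded $K$-stable $S(\lie p)$-submodule
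$I$. If $V_\nu$ occurs in $\overline M$ in degree at most $k$, then
$\supp \overline M$ contains a $\mathrm B$-box from $\mu$ to $\nu$ with
at most $k$ steps.
\end{prop}

Here the number of \emph{steps} of $\Box(\mu,\bn)$ is $\sum_i n_i$.

\begin{proof}
Suppose not. Then there are counterexamples $(\mu_t,I_t,\nu_t)$, for $t =
1,2,\dots$, in which $\mu_t$ is $t$-regular. Let $Y := S(\lie
p)/S^{>k}(\lie p)$. This algebra is bigraded by degree and weight, and we
take different degrees to be orthogonal. Replace $I_t$ by its image in $Y
\otimes V_{\mu_t}$, and put
\[
Z_t := \pi\big(I_t^N\big), \qquad Z'_t := \pi\big((I_t^\perp)^N\big).
\]
These are bigraded subspaces of $Y$. By Lemma \ref{Lasym}, $Y = Z_t
\oplus Z_t'$ for large $t$. Moreover, the dimension of $Z'_t$ in degree
$j \leq k$ and weight $\beta$ is the multiplicity of $V_{\mu_t+\beta}$ in
the degree $j$ part of the quotient $\overline M_t$. After passing to a
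subsequence, we may assume that these dimensions and the difference
$\nu_t-\mu_t$ do not depend on $t$. We may also assume that $Z_t \to Z$
and $Z_t' \to Z'$ in the Grassmannians of $Y$.

Let $z \in Z$ and $z' \in Z'$. By Lemma \ref{Lasym}, there are $w_t \in
I_t$ and $w'_t \in I_t^\perp$ such that
\[
\| w_t - z \otimes v_{\mu_t} \| \to 0, \qquad
\| w'_t - z' \otimes v_{\mu_t} \| \to 0.
\]
For $f \in Y$ we have $fw_t \in I_t$, so $\langle fw_t,w_t' \rangle = 0$.
The norm of multiplication by $f$ on $Y \otimes V_{\mu_t}$ does not
depend on $t$. Passing to the limit gives $\langle fz,z' \rangle = 0$.
The case $f=1$ shows that $Z = (Z')^\perp$, since the dimensions are
complementary. The general case then shows that $Z$ is an ideal of $Y$.

It follows that a weight $\beta$ occurs in $Y/Z$ exactly when
$V_{\mu_t+\beta}$ occurs in $\overline M_t$ in degree at most $k$. In
particular $\nu_t-\mu_t$ occurs in $Y/Z$. So some monomial of this
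weight, in a basis of weight vectors of $\lie p$, lies outside $Z$. As
$Z$ is an ideal, all divisors of this monomial lie outside $Z$. Their
weights, shifted by $\mu_t$, form the required box in $\supp \overline
M_t$. This is a contradiction.
\end{proof}

\begin{cor}\label{Clocal}
For each $u \geq 0$ there are constants $k(u)$ and $R(u)$ with the
following property. Let $M$ be a simple $(\lie g,K)$-module, let $\mu,\nu
\in \supp M$ satisfy $|\nu-\mu| \leq u$, and suppose $\mu$ is
$R(u)$-regular. Then $\supp M$ contains a $\mathrm B$-box from $\mu$ to
$\nu$ with at most $k(u)$ steps.
\end{cor}

\begin{proof}
Take $\phi$ and $\Delta_\mu$ as in the proof of Theorem \ref{TB}(1). The
order ideal $\Delta_\mu$ contains a solution of $\Gamma\bn = \nu-\mu$, so
it contains a solution $\bn$ that is minimal in $\Z_+^s$. By Dickson's
lemma, each lattice vector of norm at most $u$ admits only finitely many
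minimal solutions. Hence the filtration degree of $a^{\bn}$ is bounded by
some $k = k(u)$. Since $a^{\bn}\phi \neq 0$, the module $V_\nu$ occurs in
$\cU_{\leq k}\phi(V_\mu)$.

Filter $M$ by the subspaces $\cU_{\leq j}\phi(V_\mu)$. These are stable
under $\lie k$, so $\gr M$ is a graded equivariant quotient of $S(\lie p)
\otimes V_\mu$. It has the same support as $M$, and it contains $V_\nu$
in degree at most $k$. Now apply Proposition \ref{Plocal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TC}]
Put $S = \supp M$.

(1) By Proposition \ref{Ppoly}(1), the tangent cone at $\mu$ is generated
by the $\gamma_i$ with $\mu+\gamma_i \in S$. Suppose $\mu$ is
$R(\|\Gamma\|)$-regular. By Corollary \ref{Clocal}, each such $\gamma_i$
is a sum of weights $\beta$ of $\lie p$ with $\mu+\beta \in S$. This
proves the first assertion.

If a face of $\cP(M)$ contains a point $x$, then by Proposition
\ref{Ppoly}(3) it contains some $\mu \in S$ within distance $r\|\Gamma\|$
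of $x$. If $x$ is sufficiently regular, the first assertion applies to
$\mu$. The face determines a face of the tangent cone at $\mu$, which is
generated by a subset of the generators of that cone. This proves the
second assertion.

(2) Choose a basis of $\Lambda$ in which all minors of $\mathrm B$ lie in
$\{0,\pm1\}$, and define the subspaces $H_j$ using this basis. Put
\[
u_0 := r\|\Gamma\|, \qquad
u_j := u_{j-1} + k(2u_{j-1})\,\|\mathrm B\| \quad (1 \leq j \leq r).
\]
Take $R$ so large that every point within distance $u_r$ of an
$R$-regular point is $R(2u_{j-1})$-regular for all $1 \leq j \leq r$. Let
$x \in \cP(M) \cap \Lambda$ be $R$-regular, and put
\[
S_j := \{ y \in (S-x) \cap H_j : |y| \leq u_j \}.
\]
By Proposition \ref{Ppoly}(3), $0 \in \conv S_0$. Suppose that $0 \in
\conv S_{j-1}$. By Corollary \ref{Clocal}, any two points of $S_{j-1}$
are joined by a $\mathrm B$-box in $S-x$ with at most $k(2u_{j-1})$
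steps. All points of this box have norm at most $u_j$. Now
\eqref{Esection}, and Lemma \ref{Lslice} for the list $\mathrm B$ with
$D=e=1$, show that $0 \in \conv S_j$. For $j=r$ we conclude that $x \in
S$.
\end{proof}

\section{Application: weights of simple modules over Lie
superalgebras}\label{S6}

For a torus, the construction of Section \ref{S3} is not needed. Lemma
\ref{Lstd} applies to the enveloping algebra itself, and the list
$\Gamma$ consists of roots and zeros.

\begin{proof}[Proof of Theorem \ref{TD}]
(1) Let $\Lambda$ be the lattice spanned by the diagonal coordinates
$\varepsilon_i$, and grade $U(\lie g)$ by $\Lambda$. Choose a basis of
$\lie g$ consisting of even and odd weight vectors, and let $\Gamma$ be
the list of their weights. Each entry of $\Gamma$ is zero or has the form
$\varepsilon_i-\varepsilon_j$. So $\Gamma$ is totally unimodular.

The module $M$ is generated by any nonzero even or odd weight vector. By
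the Poincar\'e--Birkhoff--Witt theorem and Lemma \ref{Lstd}, the set $S
:= \wt M - \lambda \subset Q$ is $\Gamma$-convex. By Proposition
\ref{Ppoly}, $P := \conv S$ is a polyhedron. By Proposition \ref{Psat}
with $D=1$, we have $S = \Lambda \cap P$.

(2) Keep this notation for $M = L(\lambda)$. Let $\mathscr B'$ be the set
of pairs $(\lie b,\mu)$ such that $\lie b \supset \lie h$ is a Borel
subalgebra and $M$ has $\lie b$-highest weight $\mu$. The weight $\mu$ is
determined by $\lie b$, so $\mathscr B'$ is finite.

Let $\mathcal C$ be the convex cone of real linear forms on $\Lambda_\R$
that are bounded above on $P$. Call a form \emph{generic} if it vanishes
on no root. A generic form $\ell$ determines a Borel subalgebra $\lie b$.
It lies in $\mathcal C$ exactly when $M$ has a $\lie b$-highest weight
$\mu$, and its maximum on $P$ is then $\ell(\mu-\lambda)$. The cone
$\mathcal C$ contains the open chamber of $\lie b_0$, so the generic
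forms are dense in $\mathcal C$.

Clearly $\wt M \subset \mu - \Z_+\Phi^+_{\lie b}$ for all $(\lie b,\mu)
\in \mathscr B'$. Conversely, let $x \in Q \setminus S$. By (1), $x
\notin P$, so $\ell(x) > \max_P \ell$ for some $\ell \in \mathcal C$.
Since $P$ is a polyhedron, $\max_P \ell$ is continuous on $\mathcal C$.
We may therefore take $\ell$ to be generic. For the corresponding pair
$(\lie b,\mu)$, we get $\lambda+x \notin \mu - \Z_+\Phi^+_{\lie b}$. This
proves the formula with $\mathscr B'$ in place of $\mathscr B$.

It remains to show that $\mathscr B' = \mathscr B$. Let $(\lie b,\mu) \in
\mathscr B'$, with highest weight vector $v$, and let $\alpha$ be a
simple root of $\lie b$. If $\alpha$ is odd, then the usual odd
reflection shows that $M$ has a $\lie b'$-highest weight vector. It is
$v$ if $(\mu,\alpha) = 0$, and $e_{-\alpha}v$ otherwise.

Now let $\alpha$ be even. If $a := \langle \mu,\alpha^\vee \rangle \in
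\Z_+$, then $e_{-\alpha}^{a+1}v = 0$ by simplicity, and $e_{-\alpha}^av$
is a $\lie b'$-highest weight vector of weight $s_\alpha\mu$. Otherwise
$\mu-\Z_+\alpha \subset \wt M$, and $M$ has no $\lie b'$-highest weight.

Thus the moves are exactly the passages between adjacent chambers within
$\mathscr B'$. Since $\mathcal C$ is convex, any two of these chambers
are joined by a segment in $\mathcal C$ that crosses one wall at a time.
Hence $\mathscr B' = \mathscr B$.
\end{proof}

\begin{thebibliography}{DMP}

\bibitem[Br]{Br}
M.~Brion, \emph{Sur l'image de l'application moment}, Lecture Notes in
Math. 1296, Springer, 1987, 177--192.

\bibitem[DK1]{DK1}
G.~Dhillon and A.~Khare, \emph{Faces of highest weight modules and the
universal Weyl polyhedron}, Adv. Math. 319 (2017), 111--152.

\bibitem[DK2]{DK2}
G.~Dhillon and A.~Khare, \emph{The weights of simple modules in Category
$\mathscr O$ for Kac--Moody algebras}, J. Algebra 603 (2022), 164--200.

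\bibitem[DMP]{DMP}
I.~Dimitrov, O.~Mathieu and I.~Penkov, \emph{On the structure of weight
modules}, Trans. Amer. Math. Soc. 352 (2000), 2857--2869.

\bibitem[Fe]{Fe}
S.~L.~Fernando, \emph{Lie algebra modules with finite-dimensional weight
spaces, I}, Trans. Amer. Math. Soc. 322 (1990), 757--781.

\bibitem[GR]{GR}
V.~Ginzburg and S.~Riche, \emph{Differential operators on $G/U$ and the
affine Grassmannian}, J. Inst. Math. Jussieu 14 (2015), 493--575;
arXiv:1306.6754.

\bibitem[KV]{KV}
M.~Kashiwara and M.~Vergne, \emph{$K$-types and singular spectrum},
Lecture Notes in Math. 728, Springer, 1979, 177--200.

\bibitem[Kh]{Kh}
A.~Khare, \emph{Faces and maximizer subsets of highest weight modules},
J. Algebra 455 (2016), 32--76.

\bibitem[KT]{KT}
A.~Khare and G.~K.~Teja, \emph{A weight-formula for all highest weight
modules, and a higher order parabolic category $\mathcal O$},
arXiv:2203.05515.

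\bibitem[Kir]{Kir}
F.~Kirwan, \emph{Convexity properties of the moment mapping, III},
Invent. Math. 77 (1984), 547--552.

\bibitem[Kit]{Kit}
M.~Kitagawa, \emph{$\mathscr D$-modules on the basic affine space and
large $\lie g$-modules}, arXiv:2406.07279.

\bibitem[Ko]{Ko}
T.~Kobayashi, \emph{Admissible restrictions of irreducible
representations of reductive Lie groups: symplectic geometry and discrete
decomposability}, Pure Appl. Math. Q. 17 (2021), 1321--1343;
arXiv:1907.12964.

\bibitem[LS]{LS}
T.~Levasseur and J.~T.~Stafford, \emph{Differential operators and
cohomology groups on the basic affine space}, Studies in Lie Theory,
Progr. Math. 243, Birkh\"auser, 2006, 377--403; arXiv:math/0402416.

\bibitem[Mi]{Mi}
J.~Mickelsson, \emph{Step algebras of semi-simple subalgebras of Lie
algebras}, Rep. Math. Phys. 4 (1973), 307--318.

\bibitem[Mu]{Mu}
K.~Murota, \emph{Discrete Convex Analysis}, SIAM, 2003.

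\bibitem[MV]{MV}
I.~M.~Musson and M.~Van den Bergh, \emph{Invariants under tori of rings
of differential operators and related topics}, Mem. Amer. Math. Soc. 136
(1998), no.~650.

\bibitem[Ok]{Ok}
A.~Okounkov, \emph{Brunn--Minkowski inequality for multiplicities},
Invent. Math. 125 (1996), 405--411.

\bibitem[Sch]{Sch}
A.~Schrijver, \emph{Theory of Linear and Integer Programming}, Wiley,
1986.

\bibitem[Vo]{Vo}
D.~A.~Vogan, Jr., \emph{Singular unitary representations}, Lecture Notes
in Math. 880, Springer, 1981, 506--535.

\end{thebibliography}
\end{document}
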